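\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amssymb,mathtools,esint,enumitem,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\Orb}{\mathcal O}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\inner}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Nodal sets determine the metric and the potential]{Nodal sets determine the metric and the potential: a Hohenberg--Kohn approach to the inverse nodal problem}
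\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Inverse nodal problem, Hohenberg--Kohn theorem, Schr\"odinger operators, Weyl law, Helmholtz equation, plurisubharmonic functions}
\subjclass[2020]{Primary: 35R30. Secondary: 58J50, 35P20, 81Q10, 32U05}

\begin{abstract}
In this paper, we prove uniqueness for the inverse nodal problem in every dimension. On a closed connected manifold, or on an arbitrary bounded domain with Dirichlet conditions, the ordered sequence of nodal sets of an operator $H=-\Delta_g+v$ with smooth coefficients determines $H$ up to the trivial changes $H\mapsto\alpha H+\beta$. In particular, a Riemannian metric is determined up to scale by the nodal sets of its Laplace eigenfunctions. If the metric is known, then the ordering is not needed and the potential may be singular. We also reconstruct continuous potentials by concave maximization. The proofs require neither knowledge of the eigenvalues nor any assumption on the geodesic flow.
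\end{abstract}
\maketitle

\section{Introduction}

The nodal set of an eigenfunction is the part of a vibrating medium that stays at rest, and it can be observed without measuring any amplitude. The \emph{inverse nodal problem} asks whether these sets determine the medium, that is, the coefficients of the underlying elliptic operator.

On an interval, the answer is positive and well understood \cite{McL88,HM89,LSY99}. The nodal intervals of a high eigenfunction are short, so each of them samples the coefficients near one point. This mechanism is not available in higher dimensions, where eigenfunctions of arbitrarily high energy can have only two nodal domains \cite{Lew77}.

The closest earlier work is the memoir of Hald and McLaughlin \cite{HM96}. They recovered a sufficiently smooth potential, up to a constant, on a rectangle whose sides satisfy a Diophantine condition. Related results were obtained for the mass density of a rectangular membrane \cite{LM97} and for three-dimensional boxes \cite{KM98}. These works compare the eigenfunctions with products of sines and are therefore tied to separable geometries. The results on metrics that we know of also concern explicit separable families \cite{GKS06,Kla09}. To the best of our knowledge, the two basic questions have remained open:
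\begin{enumerate}[label=(\arabic*)]
\item Do the nodal sets determine the potential on a general domain or manifold?
\item Do they determine the principal part of the operator, that is, a general Riemannian metric?
\end{enumerate}

Our starting point comes from density functional theory. Carvalho Corso \cite{Cor25} proved the Hohenberg--Kohn theorem \cite{HK64} for non-interacting fermions on the circle with distributional potentials (see \cite{Cor26} for later work). His key idea is to deduce from the variational principle that multiplication by the difference of the two potentials preserves the span of the occupied orbitals, and then to show that only constants can do so. He also noticed that the theorem fails for excited states, because a point interaction placed at a node is not felt.

We put both observations to use. An infinitely high wall along the whole nodal set is not felt either, and it turns an excited state into a ground state. The densities are not part of our data, but Weyl's law supplies them: the density of the first $N$ orbitals is asymptotically uniform for every potential. This leads to an asymptotic form of the argument of \cite{Cor25}, which settles the first question. For the second, we add a rigidity theorem for the Helmholtz equation. Our contributions are the following.
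\begin{enumerate}[label=(\roman*)]
\item We establish a concave variational principle that involves only the nodal sets and singles out the potential. It gives a convergent reconstruction scheme.
\item For a known metric, we prove that the unordered nodal sets determine the potential up to a constant. The domain is arbitrary, and for $d\ge3$ the potential may be any function in $L^{d/2}$.
\item We prove that the ordered nodal sets determine a smooth metric and a smooth potential simultaneously.
\end{enumerate}

\section{Main results}

We first describe the setting and then state the theorems.

\subsection{Notation}
Let $M$ be a closed smooth manifold of dimension $d\ge1$, and let $\Omega\subset M$ be open, connected and non-empty. Nothing is assumed about $\partial\Omega$, and $\Omega=M$ is allowed. This covers bounded Euclidean domains (embedded in a torus) and compact manifolds with boundary (embedded in the double). All metrics are smooth on $M$.

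We write $\V$ for the space of real functions $v\in L^1(\Omega)$ such that, for every $\epsilon>0$,
\begin{equation}\label{eq:form}
\int_\Omega|v||\psi|^2\le\epsilon\norm{\nabla\psi}^2+C_\epsilon\norm{\psi}^2\qquad\text{for all }\psi\in H^1_0(\Omega).
\end{equation}
This space does not depend on the metric. It contains $L^1$ if $d=1$, every $L^p$ with $p>1$ if $d=2$, and $L^{d/2}$ if $d\ge3$. The operator $H(g,v)=-\Delta_g+v$ is defined by the form
\[
q_v(\psi)=\int_\Omega|\nabla\psi|^2+v|\psi|^2,\qquad\psi\in H^1_0(\Omega),
\]
and has discrete spectrum. An \emph{eigenbasis} is any orthonormal basis $(\phi_n)_{n\ge1}$ of real eigenfunctions with eigenvalues $\lambda_1\le\lambda_2\le\cdots$.

Elements of $H^1_0(\Omega)$ are extended by zero and identified with their quasi-continuous representatives. The \emph{nodal set} of $\phi$ is $Z(\phi)=\{x\in\Omega:\phi(x)=0\}$. Equality of nodal sets is only required up to sets of capacity zero. For $w\in\V$ and a nodal set $Z$, let
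\[
E(Z,w)=\inf\{q_w(\psi):\psi\in H^1_0(\Omega),\ \norm\psi=1,\ \psi=0\text{ quasi-everywhere on }Z\}.
\]
This is the one-particle version of the fixed-node energy of quantum Monte Carlo \cite{Cep91}.

Finally, a sequence of finite sets $I_k\subset\N$ is called \emph{full} if $\max I_k\to\infty$ and $|I_k|/\max I_k\to1$. Every subset of $\N$ of upper density one contains a full sequence.

\subsection{Main results}
Given the nodal sets $Z_n=Z(\phi_n)$ of an eigenbasis of $H(g,v)$ and a finite set $I\subset\N$, define
\begin{equation}\label{eq:functional}
\E_I(w)=\frac1{|I|}\sum_{n\in I}E(Z_n,w)-\fint_\Omega w,\qquad w\in\V.
\end{equation}
This functional is concave, is unchanged when a constant is added to $w$, and can be computed from $g$ and the nodal sets. It is modelled on Lieb's dual functional \cite{Lie83}, with the uniform density as target.

\begin{theorem}[Variational principle for nodal sets]\label{thm:variational}
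Let $v,w\in\V$ and let $(I_k)$ be full. If $w-v$ is not constant, then
\[
\limsup_{k\to\infty}\bigl(\E_{I_k}(w)-\E_{I_k}(v)\bigr)<0.
\]
\end{theorem}

\begin{corollary}[Reconstruction]\label{cor:reconstruction}
Let $\mathcal K$ be a compact subset of $L^\infty(\Omega;\R)$ that consists of functions of mean zero and contains $v-\fint v$. If $(I_k)$ is full and $w_k$ maximizes $\E_{I_k}$ over $\mathcal K$, then $w_k\to v-\fint v$ uniformly.
\end{corollary}

As in density functional theory, a strict variational principle implies uniqueness. This answers the first question.

\begin{theorem}[Nodal sets determine the potential]\label{thm:potential}
Let $v,v'\in\V$, and let $(\phi_n)$ and $(\phi_n')$ be eigenbases of $H(g,v)$ and $H(g,v')$. Suppose that there are a set $S\subset\N$ of upper density one and an injection $\sigma:S\to\N$ such that $Z(\phi_n)=Z(\phi'_{\sigma(n)})$ for all $n\in S$. Then $v'-v$ is constant.
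\end{theorem}

The next theorem answers the second question.

\begin{theorem}[Nodal sets determine the operator]\label{thm:metric}
Let $g,g'$ be two metrics, and let $v,v'\in\V$ be smooth on a dense open subset of $\Omega$. Let $(\phi_n)$ and $(\phi'_n)$ be eigenbases of $H(g,v)$ and $H(g',v')$. Suppose that $Z(\phi_n)=Z(\phi_n')$ for all $n$ in a set of upper density one. Then there are constants $\alpha>0$ and $\beta\in\R$ such that
\[
g'=\alpha^{-1}g\quad\text{and}\quad v'=\alpha v+\beta\qquad\text{on }\Omega.
\]
\end{theorem}

The conclusion says that $H(g',v')=\alpha H(g,v)+\beta$. Such operators have the same ordered eigenfunctions, so it cannot be improved.

\begin{remark}[Inhomogeneous membranes]
Let $m>0$ and the positive definite matrix $a$ be smooth on the closure of a bounded Euclidean domain. Multiplication by a positive function conjugates $-m^{-1}\operatorname{div}(a\nabla\,\cdot\,)$ to an operator $H(g,v)$ with $g^{-1}=a/m$. Hence the nodal sets determine $a/m$ up to a constant factor. In particular, they determine the mass density of a membrane of any shape, up to such a factor.
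\end{remark}

\begin{remark}[On the hypotheses]\label{rem:sharp}
Let $d\ge2$. The ordering cannot be dropped from Theorem~\ref{thm:metric}: all flat metrics on $\R^d/\mathbb Z^d$ have the same trigonometric eigenfunctions, in different orders. Also, an arbitrary infinite set $S$ does not suffice in Theorem~\ref{thm:potential}. Let $\Omega=\Omega_0\times(0,1)$, and let $v$ depend only on the last variable. The products of the eigenfunctions of $\Omega_0$ with the ground state on $(0,1)$ have nodal sets independent of $v$. Their number among the first $N$ eigenfunctions is of order $N^{1-1/d}$.
\end{remark}

\subsection{Outline of the paper}
Theorems~\ref{thm:variational} and~\ref{thm:potential} are proved in Section~\ref{sec:HK}. If the variational principle were not strict, then multiplication by $\arctan(w-v)$ would map most orbitals nearly to multiples of themselves. In \cite{Cor25}, the corresponding exact statement confines the multiplier to the spectrum of a finite matrix. Here the number of orbitals tends to infinity, and we show instead that the multiplier is invariant under the geodesic flow.

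The proof of Theorem~\ref{thm:metric} has two parts. In Section~\ref{sec:rigidity} we study two solutions on $\R^d$ of different Helmholtz equations that have the same sign. Their entire extensions factor as $pq$ and $pq'$, with $q,q'\ge0$ on $\R^d$. We show that non-negative factors contribute no frequencies at large scales, so that the two solutions have the same extreme frequencies. This is a large-scale analogue of the theorem of Brelot and Choquet that a non-constant factor of a harmonic polynomial changes sign \cite{BC55}. In Section~\ref{sec:metric} we produce such a pair by magnifying eigenfunctions to the scale of the wavelength.

Section~\ref{sec:background} contains the Weyl laws and the facts on plurisubharmonic functions used in these proofs. For the use of holomorphic extensions in nodal geometry, we are indebted to \cite{DF88,Zel07}. Section~\ref{sec:conclusion} lists some remaining problems.

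\section{Mathematical background}\label{sec:background}

\subsection{Weyl laws}
Fix an eigenbasis of $H(g,v)$ and a full sequence $(I_k)$. We write $\Av$ for the average over $n\in I_k$, and set
\[
N=\max I_k,\qquad\hbar=\lambda_N^{-1/2},\qquad\inner{f}_n=\int_\Omega f\phi_n^2 .
\]
Let $\nu$ be the normalized Liouville measure on $B^*\Omega=\{(x,\xi):x\in\Omega,\ |\xi|_g<1\}$. We use the semiclassical calculus on $M$ as in \cite[Chapters 5 and 14]{Zwo12}. The following lemma is classical for smooth data. We include a proof because $\Omega$ and $v$ are rough.

\begin{lemma}[Weyl laws]\label{lem:Weyl}
Let $v\in\V$. Then the following hold.
\begin{enumerate}[label=(\roman*)]
\item $n\lambda_n^{-d/2}\to(2\pi)^{-d}|B^*\Omega|$ as $n\to\infty$.
\item $\Av\inner{\phi_n,A\phi_n}\to\int a\,d\nu$ for every semiclassical pseudodifferential operator $A$ of order zero with principal symbol $a$.
\item $\Av\inner w_n\to\fint_\Omega w$ for every $w\in\V$.
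\end{enumerate}
\end{lemma}

\begin{proof}
(i) The Dirichlet heat kernel of $\Omega$ lies between those of its smooth subdomains and that of $M$. Hence $(4\pi t)^{d/2}\operatorname{tr}e^{t\Delta_\Omega}\to|\Omega|$ as $t\to0$, and Karamata's theorem gives the case $v=0$. The general case follows from \eqref{eq:form} and the min-max principle.

(ii) By \eqref{eq:form}, $\norm{\nabla\phi_n}^2/\lambda_n\to1$. Together with (i), this gives $\Av\hbar^2\norm{\nabla\phi_n}^2\to d/(d+2)$. Therefore every semiclassical measure $\nu'$ of the states $\Av|\phi_n\rangle\langle\phi_n|$ is a probability measure, and
\[
\int|\xi|^2\,d\nu'\le\frac d{d+2}=\int|\xi|^2\,d\nu.
\]
For $a\in C_c^\infty(T^*M)$, Bessel's inequality gives
\[
\sum_n\norm{A\phi_n}^2\le\norm{A1_\Omega}_{\rm HS}^2=(2\pi\hbar)^{-d}\Bigl(\int_{T^*\Omega}|a|^2+o(1)\Bigr).
\]
Thus $\nu'\le|B^*\Omega|^{-1}1_{T^*\Omega}\,dx\,d\xi$. Among probability measures with this bound, $\nu$ is the only minimizer of $\int|\xi|^2$. Hence $\nu'=\nu$.

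(iii) For smooth $w$ this is contained in (ii). It therefore suffices to show that $\limsup\Av\inner{|w|}_n\le C\norm w_{L^1}$, with $C$ independent of $w\in\V$. Let $\Pi$ be the spectral projection of $-\Delta_\Omega$ onto $[0,4\lambda_N]$, and let $r_n=\phi_n-\Pi\phi_n$. By the heat kernel comparison and (i),
\[
\sum_n|\Pi\phi_n(x)|^2\le\Pi(x,x)\le CN.
\]
Since $\norm{\nabla r_n}^2\ge4\lambda_N\norm{r_n}^2$, condition \eqref{eq:form} gives $\int(|v|+|w|)r_n^2\le\epsilon_k\norm{\nabla r_n}^2$ with $\epsilon_k\to0$. Testing the eigenvalue equation with $r_n$, we find for $n\le N$ that
\[
\tfrac34\norm{\nabla r_n}^2\le-\int v\phi_nr_n\le\int|v||\Pi\phi_n|^2+2\int|v|r_n^2.
\]
Thus $\Av\norm{\nabla r_n}^2$ is bounded, and $\Av\inner{|w|}_n\le C\norm w_{L^1}+O(\epsilon_k)$.
\end{proof}

\subsection{Plurisubharmonic functions}
We write $z=x+iy\in\C^d$ and denote real and complex balls by $B(a,r)$ and $\B(a,r)$, with $B_r=B(0,r)$. Plurisubharmonic (psh) functions are never identically $-\infty$, and their convergence is meant in $L^1_\loc$.

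We use the following compactness theorem throughout \cite[Theorem 4.1.9]{Hor90}. A sequence of psh functions on a domain that is locally bounded above, and does not tend to $-\infty$ locally uniformly, has a convergent subsequence with psh limit. Moreover,
\begin{equation}\label{eq:Hartogs}
\Phi_j\to\Phi\ \text{ and }\ z_j\to z\quad\Longrightarrow\quad\limsup_j\Phi_j(z_j)\le\Phi(z).
\end{equation}
In particular, $\Phi_j\le\Phi+o(1)$ locally uniformly if $\Phi$ is continuous. The next lemma is also standard.

\begin{lemma}[Real averages]\label{lem:real}
If $a\in\R^d$ and $\Phi\le0$ is psh on $\B(a,2r)$, then $\fint_{B(a,r)}\Phi\,dx\ge C_d\sup_{\B(a,r)}\Phi$.
\end{lemma}

\begin{proof}
We may assume that $r=1$ and that the supremum is $-1$. By compactness, $\Phi$ is then bounded in $L^1_\loc$ by dimensional constants. Consider a product of $d$ upper half-discs of a small fixed radius, centered at a point of $\overline{B(a,1)}$. A fixed compact ball inside this product contains a point at which $\Phi\ge-C$. Apply Poisson's inequality at that point, in each variable separately. Since $\Phi\le0$, this bounds from below the integral of $\Phi$ over a small real cube. Finitely many such cubes cover $B(a,1)$.
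\end{proof}

For a psh function $\Phi$ on $\C^d$, $a\in\R^d$ and $r>0$, put $\Phi_{a,r}(z)=r^{-1}\Phi(a+rz)$. Let $\Orb(\Phi)$ be the closure of the set of these rescalings. A \emph{tangent} of $\Phi$ is a limit of functions $\Phi_{a,r}+c$ with $c\in\R$. Tangents of tangents are tangents. The support function of a non-empty compact convex set $K\subset\R^d$ is $h_K(y)=\max_{\xi\in K}\xi\cdot y$.

Limits under dilations alone can be complicated \cite{HS98}. The next lemma shows that translations allow us to reach a simple one.

\begin{lemma}[Homogeneous tangents]\label{lem:tangent}
Let $\Phi$ be psh on $\C^d$.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $\Phi(z)\le C|y|$. Then $h_\Phi(y)=\sup_{a,r}\Phi_{a,r}(iy)$ is a support function. If it is differentiable at $\omega\ne0$, then $\Orb(\Phi)$ contains a function $h_K(y)$ with $h_K\le h_\Phi$ and $h_K(\omega)=h_\Phi(\omega)$.
\item In general, $\Phi$ has a tangent of the form $b\cdot x+h_K(y)$ with $b\in\R^d$.
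\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the three lines theorem, $\sup_x\Phi(x+iy)$ is convex in $y$. Hence $h=h_\Phi$ is convex, positively homogeneous and finite. Every $\Psi\in\Orb(\Phi)$ satisfies $\Psi(z)\le h(y)$. We first find $\Psi\in\Orb(\Phi)$ such that
\begin{equation}\label{eq:lines}
\Psi(x+it\omega)=th(\omega)\qquad\text{for all }x\in\R^d,\ t>0.
\end{equation}

Call $x\in\R^d$ \emph{good} for $\Psi$ if $\Psi(x+i\omega)=h(\omega)$. The function
\[
\psi_x(\zeta)=\Psi(x+\zeta\omega)-h(\omega)\im\zeta
\]
is subharmonic and non-positive in the upper half-plane. If $x$ is good, then $\psi_x$ vanishes there identically. Good points therefore remain good when $\Psi$ is translated along $\R\omega$. By \eqref{eq:Hartogs}, they also remain good under limits. By compactness and the definition of $h$, the origin is good for some $\Psi\in\Orb(\Phi)$.

Fix such a $\Psi$ and a point $x_0\in\R^d$. The psh functions
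\[
z\mapsto\Psi(z+it\omega)-th(\omega)-\nabla h(\omega)\cdot y
\]
vanish at $0$. As $t\to\infty$, they are bounded above by $o(1)$ locally uniformly, because $h$ is differentiable at $\omega$. By Lemma~\ref{lem:real}, their restrictions to $\R^d$ tend to zero in $L^1_\loc(\R^d)$. Hence there are real points $x_t\to x_0$ with $\psi_{x_t}(it)\to0$. The Phragm\'en--Lindel\"of principle in $\{\im\zeta>1\}$ then gives $s_t\in\R$ with $\psi_{x_t}(s_t+i)\to0$. A subsequence of $\Psi(\,\cdot+s_t\omega)$ converges, and its limit has $x_0$ as a good point in addition to all the previous ones. We repeat this along a dense sequence of points $x_0$ and pass to a limit once more. By upper semicontinuity, all points are then good. This proves \eqref{eq:lines}.

Property \eqref{eq:lines} passes to every element of $\Orb(\Psi)$, so $\Orb(\Psi)$ is compact. By Zorn's lemma, it contains a minimal non-empty closed set that is invariant under rescalings. Let $\Theta$ belong to this set, and let $h_\Theta$ be differentiable at $\omega'\neq0$. By the first step, some $\Theta'\in\Orb(\Theta)$ satisfies \eqref{eq:lines} with $(h_\Theta,\omega')$ in place of $(h,\omega)$. Minimality gives $\Theta\in\Orb(\Theta')$, so $\Theta$ satisfies it too. Since such $\omega'$ are dense, $\Theta(z)=h_\Theta(y)$ everywhere. This is the required function.

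(ii) By Lemma~\ref{lem:real}, $\Phi$ is finite at some $x_1\in\R^d$. For large $A$, the function $\Phi(x)-A|x-x_1|^2$ on $\R^d$ has a finite local maximum at some point $a$. With $b=2A(a-x_1)$, the psh function
\[
\widetilde\Phi(z)=\Phi(a+z)-\Phi(a)-\re(b\cdot z+Az\cdot z)
\]
vanishes at $0$ and is non-positive at nearby real points. Apply the two constants theorem to $\zeta\mapsto\widetilde\Phi(x+\zeta y/|y|)$ on a small upper half-disc. This gives $\widetilde\Phi(z)\le C|y|$ near $0$. Hence, along a sequence $r\to0$, the functions $\widetilde\Phi_{0,r}$ converge to some $\Psi\le C|y|$. Then $b\cdot x+\Psi$ is a tangent of $\Phi$, and we apply (i) to $\Psi$.
\end{proof}

\section{The Hohenberg--Kohn theorem for nodal sets}\label{sec:HK}

In this section the metric is fixed. We need two lemmas. The first is the familiar observation behind Courant's theorem, in a form that requires no regularity.

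\begin{lemma}[Excited states as ground states]\label{lem:wall}
If $\phi$ is a real eigenfunction of $H(g,v)$ with eigenvalue $\lambda$, then $E(Z(\phi),v)=\lambda$.
\end{lemma}

\begin{proof}
The trial state $\phi$ gives $E(Z(\phi),v)\le\lambda$. Conversely, let $\psi\in H^1_0(\Omega)$ vanish quasi-everywhere on $Z(\phi)$. To prove that $q_v(\psi)\ge\lambda\norm\psi^2$, we may assume $0\le\psi\le1$, by taking the modulus, truncating and scaling.

Given $\epsilon>0$, choose an open set $O\subset M$ of capacity less than $\epsilon$ such that, on $M\setminus O$, both $\phi$ and $\psi$ are continuous and $\phi=0$ implies $\psi=0$. Choose $e\in H^1(M)$ with $e\ge1_O$ and $\norm e_{H^1}^2<\epsilon$. On the compact set $\{\psi\ge\epsilon\}\setminus O$ we have $|\phi|\ge\delta$ for some $\delta>0$. Thus $\psi_\epsilon=(\psi-\epsilon-e)_+\in H^1_0(\Omega)$ vanishes where $|\phi|<\delta$. We may therefore test the eigenvalue equation with $\psi_\epsilon^2/\phi$, which gives
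\[
q_v(\psi_\epsilon)-\lambda\norm{\psi_\epsilon}^2=\int\Bigl|\nabla\psi_\epsilon-\psi_\epsilon\frac{\nabla\phi}\phi\Bigr|^2\ge0 .
\]
Since $\psi_\epsilon\to\psi$ in $H^1$, the claim follows.
\end{proof}

The second lemma replaces the linear algebra step in the proof of \cite[Theorem 2.5]{Cor25}.

\begin{lemma}[Almost diagonal multipliers]\label{lem:multiplier}
Let $F\in L^\infty(\Omega;\R)$. If $\Av\norm{(F-\inner F_n)\phi_n}^2\to0$ along a full sequence, then $F$ is constant.
\end{lemma}

\begin{proof}
Let $a\in C_c^\infty(B^*\Omega)$. Let $A$ be a quantization of $a$ whose kernel is smooth and compactly supported in $\Omega\times\Omega$. The operator $T=i\hbar[-\Delta,A]$ is uniformly bounded and has principal symbol $\{|\xi|^2,a\}$. Testing the eigenvalue equation with $A\phi_n$ and $A^*\phi_n$ and subtracting, we get
\[
|\inner{\phi_n,T\phi_n}|\le\hbar\int|v||\phi_n|\bigl(|A\phi_n|+|A^*\phi_n|\bigr).
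\]
By Bessel's inequality, $\sum_n|A\phi_n(x)|^2\le\int|A(x,x')|^2dx'\le CN$, and the same holds for $A^*$. Cauchy--Schwarz and Lemma~\ref{lem:Weyl}(iii) now give $\Av|\inner{\phi_n,T\phi_n}|=O(\hbar)$. By the hypothesis,
\[
\Av\inner{F\phi_n,T\phi_n}=\Av\bigl(\inner F_n\inner{\phi_n,T\phi_n}\bigr)+o(1)\to0 .
\]
The left-hand side also tends to $\int F\{|\xi|^2,a\}\,d\nu$. For smooth $F$ this is Lemma~\ref{lem:Weyl}(ii). The general case follows by approximation, since $\Av\norm{(F-f)\phi_n}^2\to\fint|F-f|^2$ for smooth $f$.

As $a$ is arbitrary, $\{|\xi|^2,F\}=2\sum g^{jl}\xi_j\partial_lF$ vanishes as a distribution on $B^*\Omega$. Hence $\nabla F=0$, and $F$ is constant because $\Omega$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:variational}]
Put $W=w-v$ and $c_n=E(Z_n,w)-\lambda_n$. Let $f\in C^\infty(M;\R)$. Testing the eigenvalue equation with $f^2\phi_n$ gives $q_v(f\phi_n)=\lambda_n\inner{f^2}_n+\inner{|\nabla f|^2}_n$. Since $f\phi_n$ vanishes on $Z_n$, it follows that
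\begin{equation}\label{eq:Q}
Q_n(f):=\inner{|\nabla f|^2+(W-c_n)f^2}_n\ge0 .
\end{equation}
In particular, $\delta_n:=Q_n(1)=\inner W_n-c_n\ge0$. By Lemmas~\ref{lem:wall} and~\ref{lem:Weyl}(iii),
\[
\E_{I_k}(w)-\E_{I_k}(v)=\Av c_n-\fint W=-\Av\delta_n+o(1).
\]
Suppose that $\Av\delta_n\to0$ along a subsequence, which is again full. We must show that $W$ is constant.

Write $\Cov_n(W,f)=\inner{Wf}_n-\inner W_n\inner f_n$. This is the bilinear form of $Q_n$ evaluated at $1$ and $f-\inner f_n$. The Cauchy--Schwarz inequality for $Q_n$, together with $|c_n|\le\inner{|W|}_n+\delta_n$, gives
\[
|\Cov_n(W,f)|^2\le\delta_n\,Q_n(f-\inner f_n)\le C_f\,\delta_n\bigl(1+\inner{|W|}_n+\delta_n\bigr).
\]
Hence $\Av|\Cov_n(W,f)|\to0$ for every smooth $f$.

Now let $F=\arctan W$. For smooth $f$ with $|f|\le2$ and any $t>0$,
\[
|\Cov_n(W,F-f)|\le2t\inner{|F-f|}_n+8\inner{|W|1_{\{|W|>t\}}}_n .
\]
By Lemma~\ref{lem:Weyl}(iii), the limiting average of the right-hand side is arbitrarily small if we choose first $t$ and then $f$. Thus $\Av\Cov_n(W,F)\to0$. Since $\arctan$ is increasing and $1$-Lipschitz,
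\[
\norm{(F-\inner F_n)\phi_n}^2=\frac12\iint\bigl(F(x)-F(x')\bigr)^2\phi_n(x)^2\phi_n(x')^2\le\Cov_n(W,F).
\]
By Lemma~\ref{lem:multiplier}, $F$ is constant, and so is $W$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reconstruction}]
Each $\E_I$ is $2$-Lipschitz on $L^\infty$, so maximizers exist. If $w_k\to w$ along a subsequence, then
\[
\E_{I_k}(w)-\E_{I_k}(v)\ge-2\norm{w_k-w}_{L^\infty}\to0.
\]
Theorem~\ref{thm:variational} forces $w=v-\fint v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:potential}]
For $n\in S$, Lemma~\ref{lem:wall} gives $\lambda_n=E(Z_n,v)$ and $\lambda'_{\sigma(n)}=E(Z_n,v')$. By \eqref{eq:form}, the ratio of these numbers tends to $1$. Lemma~\ref{lem:Weyl}(i) then gives $\sigma(n)/n\to1$. So if $I_k\subset S$ is a full sequence, then $\sigma(I_k)$ is full as well.

The functional \eqref{eq:functional} for $(\phi_n)$ and $I_k$ coincides with the one for $(\phi_n')$ and $\sigma(I_k)$. If $v'-v$ were not constant, Theorem~\ref{thm:variational} would give both $\E_{I_k}(v')<\E_{I_k}(v)$ and $\E_{I_k}(v)<\E_{I_k}(v')$ for large $k$. This is impossible.
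\end{proof}

\begin{remark}[Thinner sets of data]\label{rem:thin}
Let $v,v'$ be continuous on $M$. Then any infinite sequence of common nodal sets suffices, provided that along it both $\phi_n^2$ and $(\phi'_{\sigma(n)})^2$ tend weakly to the uniform probability measure. Indeed, take $W=v'-v$ and a subsequence with $c_n\to c$. Passing to the limit in \eqref{eq:Q} and in its counterpart for $\phi'_{\sigma(n)}$ gives $\int|\nabla f|^2\pm(W-c)f^2\ge0$. Taking $f=1+tf_1$ with $t\to0$ yields $W=c$.
\end{remark}

\section{Rigidity of Helmholtz solutions with the same sign}\label{sec:rigidity}

Let $G$ and $G'$ be positive definite quadratic forms on $\R^d$, and let $D=-i\nabla$. This section is devoted to the following result.

\begin{theorem}[Sign rigidity]\label{thm:rigidity}
Let $u,u'$ be non-zero real solutions of $G(D)u=u$ and $G'(D)u'=u'$ on $\R^d$ with $uu'\ge0$. If $u$ is a tempered distribution, then $G'(\xi)\ge1$ for every $\xi\in\supp\widehat u$.
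\end{theorem}

No growth condition is imposed on $u'$. The pair $u=\sin x_1$, $u'=e^{x_2}\sin x_1$ shows that the inequality can be strict.

Recall that a harmonic function $F$ on $B(a,r)$ extends holomorphically, with
\begin{equation}\label{eq:extension}
\sup_{\B(a,cr)}|F|\le C\sup_{B(a,r)}|F|
\end{equation}
for dimensional constants $c,C>0$. If $-\Delta f=R^2f$, then $e^{Rt}f(x)$ is harmonic in $(x,t)$. Hence all Helmholtz solutions on $\R^d$ extend to entire functions. An entire function is called \emph{real} if it is real on $\R^d$.

\begin{definition}[Profiles]
Let $R_j\to\infty$, and let $f_j$ be non-zero real entire functions. We say that $(f_j)$ has \emph{profile} $\Phi$ if $R_j^{-1}\log|f_j|$ converges to the psh function $\Phi$ on $\C^d$. We call $(f_j)$ a \emph{$G$-sequence} if $G(D)f_j=R_j^2f_j$.
\end{definition}

Sequences that appear together always have the same rates $R_j$. Every profile satisfies $\Phi(\bar z)=\Phi(z)$. In particular, $K=-K$ for a profile of the form $b\cdot x+h_K(y)$.

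Our first lemma shows that the sign of a solution controls its growth. It uses the orthogonality argument of \cite{BC55}. Compare also \cite{LoM16}.

\begin{lemma}[Growth from sign]\label{lem:growth}
Suppose that $(f_j)$ has a profile, that $(f_j')$ is a $G'$-sequence, and that $f_jf_j'\ge0$ on $\R^d$. Then, after multiplication by positive constants, a subsequence of $(f_j')$ has a profile.
\end{lemma}

\begin{proof}
After a linear change of variables, $G'(\xi)=|\xi|^2$. Normalize $\sup_{B_1}|f_j'|=1$ and drop the index $j$. We work in $d+1$ variables with the harmonic function $F(x,t)=e^{Rt}f'(x)$, and we regard $f$ as independent of $t$. It suffices to prove that, for every fixed $\rho>0$,
\begin{equation}\label{eq:doubling}
\sup_{B_{\rho/2}}|F|\le e^{C_\rho R}\sup_{B_{\rho/4}}|F|.
\end{equation}
Indeed, \eqref{eq:doubling} and \eqref{eq:extension} show that $R^{-1}\log|f'|$ is locally bounded above, and the compactness theorem applies. By scaling, we may take $\rho=1$.

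Expand $F=\sum F_l$ in homogeneous harmonic polynomials. Then $\norm{F_l}_{L^2(B_1)}\le C4^l\sup_{B_{1/4}}|F|$, and $F_l$ is orthogonal on $B_1$ to all polynomials of degree less than $l$. Since $|f|\le e^{CR}$ on $\B(0,8)$, the Taylor polynomial $T_l$ of $f$ of degree less than $l$ satisfies $|f-T_l|\le e^{CR}8^{-l}$ on $B_1$. As $fF\ge0$,
\begin{equation}\label{eq:upper}
\int_{B_1}|fF|=\sum_l\int_{B_1}(f-T_l)F_l\le e^{CR}\sup_{B_{1/4}}|F| .
\end{equation}

We now bound the same integral from below. For $a\in B_1$, the function $m(s)=\log\sup_{\B(a,s)}|f|$ is convex in $\log s$, and $|m(2)|+|m(4)|\le CR$. Hence there is $\kappa=C_0R$, independent of $a$, such that
\[
m(2s)-m(s)\le\kappa\quad\text{and}\quad m(s)\ge\kappa\log s-\kappa\qquad\text{for }0<s\le1 .
\]
Let $a\in B_1$ maximize $(1-|a|)^{\kappa+d+1}|F(a)|$, and put $r=1-|a|$. Then $|F|\le2^{\kappa+d+1}|F(a)|$ on $B(a,r/2)$. By \eqref{eq:extension}, $|F|\le e^{CR}|F(a)|$ on $\B(a,2s)$, where $s=cr/4$. Lemma~\ref{lem:real}, applied to $\log|F|$ and to $\log|f|$ after subtracting their upper bounds, gives
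\[
\fint_{B(a,s)}\log|fF|\ge\log|F(a)|+\kappa\log r-CR .
\]
By Jensen's inequality and the choice of $a$,
\[
\int_{B_1}|fF|\ge e^{-CR}r^{\kappa+d+1}|F(a)|\ge e^{-C'R}\sup_{B_{1/2}}|F|.
\]
Together with \eqref{eq:upper}, this proves \eqref{eq:doubling}.
\end{proof}

\begin{lemma}[Common factor]\label{lem:factor}
Suppose that $(f_j)$ and $(f_j')$ have profiles and that $f_jf_j'\ge0$ on $\R^d$. Then, along a subsequence, there are factorizations
\[
f_j=p_jq_j,\qquad f_j'=p_jq_j'
\]
into real entire functions such that $q_j,q_j'\ge0$ on $\R^d$ and $(p_j)$ has a profile.
\end{lemma}

\begin{proof}
Fix $j$. The second Cousin problem is solvable on $\C^d$, so there is an entire function $p$ whose divisor is the minimum of the divisors of $f$ and $f'$. This divisor is invariant under conjugation. Hence $\overline{p(\bar z)}=e^{\ell(z)}p(z)$, where $\ell$ is entire and purely imaginary on $\R^d$. Replacing $p$ by $e^{\ell/2}p$, we may take $p$ real.

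The quotients $q=f/p$ and $q'=f'/p$ are real entire functions with $qq'\ge0$ on $\R^d$. Their common zero set $Y$ has complex codimension at least two. So $Y\cap\R^d$ is a real analytic set of dimension at most $d-2$, and $\R^d\setminus Y$ is connected. On this set $q+q'$ has no zeros and hence has constant sign. Changing the sign of $p$ if necessary, we get $q,q'\ge0$ on $\R^d$.

It remains to normalize $\Psi_j=R_j^{-1}\log|p_j|$. We have $0\le dd^c\Psi_j\le dd^c(R_j^{-1}\log|f_j|)$. Thus the currents $dd^c\Psi_j$ have locally bounded mass, and we may assume that they converge weakly. Let $\chi$ be a radial mollifier on $\C^d$. Then $\Psi_j-\Psi_j*\chi$ is the convolution of $\Delta\Psi_j$ with a fixed integrable kernel of compact support, so it is bounded in $L^1_\loc$. Moreover, $dd^c(\Psi_j*\chi)$ converges in $C^\infty$.

The operator $dd^c$ maps $C^\infty(\C^d;\R)$ onto the Fr\'echet space of smooth closed real $(1,1)$-forms. By the open mapping theorem, convergent sequences lift to convergent sequences. Hence there are entire functions $\ell_j$ such that $\Psi_j-\re\ell_j$ is bounded in $L^1_\loc$. Since $\Psi_j(\bar z)=\Psi_j(z)$, we may replace $\ell_j$ by $\frac12(\ell_j(z)+\overline{\ell_j(\bar z)})$, which is real. Then a subsequence of $e^{-R_j\ell_j}p_j$ has a profile, and the new quotients are still non-negative on $\R^d$.
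\end{proof}

The equation enters through the following observation, in the spirit of viscosity solutions.

\begin{lemma}[Dispersion relation at contact points]\label{lem:contact}
Let $(f_j)$ be a $G$-sequence and let $\psi\in C^1(\C^d;\R)$. Suppose that the maximum of $R_j^{-1}\log|f_j|-\psi$ over a fixed closed ball is attained at points $z_j$ that converge to an interior point $z_0$. Then
\[
G(\nabla_y\psi(z_0))=1+G(\nabla_x\psi(z_0)).
\]
\end{lemma}

\begin{proof}
Put $b=\nabla_x\psi(z_0)$ and $\eta=\nabla_y\psi(z_0)$. The functions $\tilde f_j(\zeta)=f_j(z_j+\zeta/R_j)/f_j(z_j)$ solve $G(D)\tilde f_j=\tilde f_j$ and equal $1$ at the origin. They satisfy $\log|\tilde f_j(\zeta)|\le\re((b-i\eta)\cdot\zeta)+o(1)$ locally uniformly on $\C^d$. By the theorems of Montel and Liouville, they converge to $e^{(b-i\eta)\cdot\zeta}$. Hence $G(\eta+ib)=1$, and we take the real part.
\end{proof}

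The next lemma is the main step.

\begin{lemma}[Non-negative factors carry no frequencies]\label{lem:positive}
Let $(f_j)$ be a $G$-sequence with profile $b\cdot x+h_K(y)$, and let $\Sigma=\{\eta\in\R^d:G(\eta)=1+G(b)\}$.
\begin{enumerate}[label=(\roman*)]
\item All extreme points of $K$ lie on $\Sigma$.
\item Suppose that $f_j=p_jq_j$ with real entire factors, that $q_j\ge0$ on $\R^d$, and that $(p_j)$ has profile $h_L(y)$. Then $L=K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Alexandrov's theorem, $h_K$ has a second-order expansion at almost every $y_0$. For such a point, put $\eta=\nabla h_K(y_0)\in K$ and
\[
\psi(z)=b\cdot x+\eta\cdot y+A|z-iy_0|^2.
\]
If $A$ is large, the profile minus $\psi$ vanishes at $iy_0$ and is at most $-|z-iy_0|^2$ nearby. By \eqref{eq:Hartogs} and the $L^1_\loc$ convergence, the maximum points in Lemma~\ref{lem:contact} tend to $iy_0$. Thus $\eta\in\Sigma$. Since $h_K(y_0)=\eta\cdot y_0$, the set $K$ and the convex hull of $K\cap\Sigma$ have the same support function. This proves (i).

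(ii) We first show that $L$ meets $\Sigma$. Consider the correlations
\[
c_j(z)=\int_{B_1}f_j(s+z)\,p_j(s)\,e^{-R_j(b\cdot s+s\cdot s)}\,ds .
\]
They are superpositions of translates of $f_j$, so they solve the same equation.

At $z=0$ the integrand is non-negative. As an entire function of $s$, it has a locally Lipschitz profile that vanishes at the origin. Lemma~\ref{lem:real} and Jensen's inequality give $c_j(0)\ge|B_r|e^{-CrR_j}$ for each small $r>0$ and all large $j$. Hence $(c_j)$ is a $G$-sequence and
\begin{equation}\label{eq:clower}
R_j^{-1}\log c_j(0)\ge-o(1).
\end{equation}

For an upper bound, choose $\chi\in C_c^\infty(B_1;[0,1])$ with $\chi=1$ on $B_{1/2}$. By Stokes' theorem, we may move the contour to $s-i\chi(s)y$. On the new contour the Jacobian is bounded, and $R_j^{-1}$ times the logarithm of the modulus of the integrand is at most
\[
b\cdot x+(1-\chi(s))h_K(y)+\chi(s)h_L(y)-|s|^2+|y|^2+o(1).
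\]
Here $h_L\ge0$, and $(1-\chi(s))h_K(y)\le|s|^2$ whenever $h_K(y)\le1/4$. Therefore, uniformly on a fixed small ball around $0$,
\begin{equation}\label{eq:cupper}
R_j^{-1}\log|c_j(z)|\le b\cdot x+h_L(y)+|y|^2+o(1).
\end{equation}

Let $h_\epsilon$ be a mollification of $h_L$ with $h_L\le h_\epsilon\le h_L+\epsilon$. Its gradient takes values in $L$. Put $\psi(z)=b\cdot x+h_\epsilon(y)+2|z|^2$. By \eqref{eq:clower} and \eqref{eq:cupper}, a subsequence of the maximum points of $R_j^{-1}\log|c_j|-\psi$ converges to some $z_0=x_0+iy_0$ with $|z_0|^2\le\epsilon$. For small $\epsilon$, Lemma~\ref{lem:contact} gives
\[
G(\nabla h_\epsilon(y_0)+4y_0)=1+G(b+4x_0).
\]
Letting $\epsilon\to0$, we find a point $\eta\in L\cap\Sigma$.

Finally, $(q_j)$ has profile $b\cdot x+h_K(y)-h_L(y)$. This function is psh, so $h_K-h_L$ is convex. It is also even and positively homogeneous. Hence $K=L+Q$ for a compact convex set $Q=-Q$. If $e\in Q$, then $\eta\pm e\in K$. By (i), $G\le G(\eta)$ on $K$, and so
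\[
G(\eta)+G(e)=\tfrac12\bigl(G(\eta+e)+G(\eta-e)\bigr)\le G(\eta).
\]
Thus $Q=\{0\}$ and $K=L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
After a linear change of variables, $G(\eta)=|\eta|^2$. Then $\widehat u$ is supported on the unit sphere, and the Paley--Wiener--Schwartz theorem gives
\begin{equation}\label{eq:PW}
|u(z)|\le C(1+|z|)^me^{|y|}
\end{equation}
for some $m$. Fix $\xi\in\supp\widehat u$. Since $u$ is real, also $-\xi\in\supp\widehat u$.

\emph{Step 1: a profile that detects $\xi$.} For $\delta>0$, choose $\theta$ with $\widehat\theta\in C_c^\infty(B(\xi,\delta))$ and $\int u\theta\ne0$. For $R>0$ and every $l$, we have $|\theta(x+iR\xi)|\le C_{l,\delta}(1+|x|)^{-l}e^{-(1-\delta)R}$. Shifting the integral $\int u\theta$ to $\R^d+iR\xi$, we find a point $a\in\R^d$ with
\[
|u(a+iR\xi)|\ge c_\delta(1+|a|)^{m+1}e^{(1-\delta)R}.
\]
By \eqref{eq:PW}, $1+|a|\le C_\delta(1+R)^me^{\delta R}$. Let $\delta_j\to0$, let $R_j\to\infty$ sufficiently fast, and put
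\[
f_j(z)=u(a_j+R_jz),\qquad f_j'(z)=u'(a_j+R_jz).
\]
Then $R_j^{-1}\log|f_j|\le|y|+o(1)$ locally uniformly, and $R_j^{-1}\log|f_j(i\xi)|\to1$. So a subsequence of $(f_j)$ has a profile $\Phi\le|y|$ with $\Phi(i\xi)=1$.

\emph{Step 2: reduction to homogeneous profiles.} The substitution $z\mapsto a+rz$ replaces the rates by $rR_j$ and a profile $\Psi$ by $\Psi_{a,r}$. Multiplication by positive constants can add any constant to a profile. Both operations preserve the equations, the sign conditions and the factorizations. By a diagonal argument, we may therefore replace the profile of one sequence by any of its tangents, while making the same substitutions in the other sequences. Profiles of the form $b\cdot x+h_K(y)$ only change by constants under rescaling, so they can be kept fixed in this process.

We do this three times. First, the convex function $h_\Phi$ satisfies $h_\Phi\le|y|$ and $h_\Phi(\xi)=1$, so it is differentiable at $\xi$. By Lemma~\ref{lem:tangent}(i), we may assume that $(f_j)$ has profile $h_K(y)$, where $K$ lies in the closed unit ball and $h_K(\xi)=1$. Thus $\xi$ is an extreme point of $K$.

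Second, by Lemmas~\ref{lem:growth} and~\ref{lem:tangent}(ii), we may assume that $(f_j')$ has profile $b\cdot x+h_{K'}(y)$.

Third, by Lemmas~\ref{lem:factor} and~\ref{lem:tangent}(ii), we may assume that $f_j=p_jq_j$ and $f_j'=p_jq_j'$, where $q_j,q_j'\ge0$ on $\R^d$ and $(p_j)$ has profile $b_0\cdot x+h_L(y)$. Multiplying $p_j$ by $e^{-R_jb_0\cdot z}$, we arrange that $b_0=0$.

\emph{Step 3: conclusion.} Lemma~\ref{lem:positive}(ii), applied to both sequences, gives $K=L=K'$. Hence $\xi$ is an extreme point of $K'$. By Lemma~\ref{lem:positive}(i), $G'(\xi)=1+G'(b)\ge1$.
\end{proof}

\section{Recovery of the metric}\label{sec:metric}

We shall magnify $\phi_n$ around well-chosen points, at which we know nothing about the size of $\phi_n'$. The following lemma provides the missing compactness. Related bounds for solutions with a common nodal set appear in \cite{LoM16,LL22}. Our proof uses an integration by parts due to Bell \cite{Bel82}.

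\begin{lemma}[Compactness from sign]\label{lem:compact}
Let $P_j$ be real second-order operators on balls that exhaust $\R^d$. Assume that their coefficients converge in $C^\infty_\loc$ to those of an elliptic operator $P$ with constant coefficients. Let $u_j,u_j'$ be real and smooth, with $u_j\to u$ in $C^\infty_\loc$, where $u\ne0$ is real analytic. If
\[
P_ju_j'=0,\qquad u_ju_j'\ge0,\qquad\sup_{B_1}|u_j'|=1,
\]
then a subsequence of $(u_j')$ converges in $C^\infty_\loc(\R^d)$ to a non-zero solution of $Pu'=0$.
\end{lemma}

\begin{proof}
Fix $\rho>1$ and put $\delta(x)=\rho-|x|$. On $\overline{B_\rho}$, the function $u$ vanishes at most to some finite order $m$. By Taylor's formula, for large $j$,
\[
\int_{B(a,r)}|u_j|\ge cr^{m+d}\qquad\text{whenever }B(a,r)\subset B_\rho.
\]
By elliptic regularity, it suffices to bound $S_j=\max_{B_\rho}\delta^{m+d}|u_j'|$.

Let this maximum be attained at $a$. Then $|u_j'|\le2^{m+d}|u_j'(a)|$ on $B(a,\delta(a)/2)$. The interior gradient estimate gives $|u_j'|\ge|u_j'(a)|/2$ on $B(a,c\delta(a))$. Hence $S_j\le C\int_{B_\rho}u_ju_j'$.

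The sphere $\partial B_\rho$ is non-characteristic for the formal adjoint $P_j^*$. Solving the Cauchy problem to finite order, we find $w_j\in C^\infty(\overline{B_\rho})$ with zero Cauchy data and $|u_j-P_j^*w_j|\le C\delta^{m+d}$, uniformly in $j$. Green's formula gives $\int_{B_\rho}u_j'P_j^*w_j=0$. Therefore
\begin{equation}\label{eq:Bell}
1\le C\int_{B_\rho}\delta^{m+d}\,\frac{|u_j'|}{S_j}.
\end{equation}

Suppose that $S_j\to\infty$ along a subsequence. Then a further subsequence of $u_j'/S_j$ converges locally uniformly in $B_\rho$ to a solution of $P\tilde u=0$ that vanishes on $B_1$. This solution is analytic, so it vanishes on $B_\rho$. The integrand in \eqref{eq:Bell} is at most $1$, and dominated convergence gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
After multiplying $H(g',v')$ by a positive constant, we may assume that $\Omega$ has the same volume in both metrics. Then $\lambda_n'/\lambda_n\to1$ by Lemma~\ref{lem:Weyl}(i). Put $G_x(\xi)=|\xi|_g^2$ and $G_x'(\xi)=|\xi|_{g'}^2$ for $\xi\in T_x^*\Omega$. We claim that $G'\ge G$. By symmetry, this gives $g'=g$ on $\Omega$, and Theorem~\ref{thm:potential} then completes the proof.

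Suppose that the claim fails. By continuity, it fails inside a coordinate ball $U\subset\Omega$ on which $v$ and $v'$ are smooth. So there are a closed ball $U_0\subset U$ and a non-empty open set $\Gamma=-\Gamma\subset\R^d$ such that
\begin{equation}\label{eq:cone}
G_x'(\xi)<G_x(\xi)<1\qquad\text{for }x\in U_0,\ \xi\in\Gamma.
\end{equation}
Fix a full sequence $(I_k)$ of indices for which the nodal sets agree.

\emph{Step 1: magnifying $\phi_n$.} Choose a real even Schwartz function $\theta\ne0$ with $\widehat\theta\in C_c^\infty(\Gamma)$. Choose real even functions $\theta_\rho\in C_c^\infty(B_\rho)$ that converge to $\theta$ in the Schwartz space as $\rho\to\infty$. In coordinates,
\[
\int\phi_n(x+\hbar s)\theta_\rho(s)\,ds=\bigl(\widehat{\theta_\rho}(\hbar D)\phi_n\bigr)(x).
\]
Since $U_0\times\Gamma\subset B^*\Omega$, Lemma~\ref{lem:Weyl}(ii) gives $c>0$ such that, for all large $\rho$,
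\[
\liminf_{k\to\infty}\Av\int_{U_0}\Bigl|\int\phi_n(x+\hbar s)\theta_\rho(s)\,ds\Bigr|^2dx\ge c .
\]
On the other hand, as soon as $\hbar\rho$ is small,
\[
\int_{U_0}\int_{B_\rho}\frac{\phi_n(x+\hbar s)^2}{(1+|s|)^{d+1}}\,ds\,dx\le C,
\]
with $C$ independent of $n$ and $\rho$.

Comparing these bounds, we find $\rho_j\to\infty$, indices $k_j$ with $\hbar_j\rho_j\to0$, and $n_j\in I_{k_j}$ and $x_j\in U_0$ with the following property. A suitable multiple $u_j(s)$ of $\phi_{n_j}(x_j+\hbar_js)$ satisfies
\[
\int_{B_{\rho_j}}\frac{u_j(s)^2}{(1+|s|)^{d+1}}\,ds=1\quad\text{and}\quad\Bigl|\int u_j\theta_{\rho_j}\Bigr|^2\ge\frac c{2C}.
\]
Along a subsequence, $x_j\to x_*\in U_0$ and $\hbar_j^2\lambda_{n_j}\to\tau\in[0,1]$. By elliptic regularity, we may also assume that $u_j\to u$ in $C^\infty_\loc$, where $G_{x_*}(D)u=\tau u$. The functions $1_{B_{\rho_j}}u_j$ converge weakly in the weighted $L^2$ space as well. Hence $u$ is tempered and $\int u\theta\ne0$.

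It follows that $\supp\widehat u$ contains a point $\xi\in\Gamma$, and that $\tau=G_{x_*}(\xi)>0$. In particular, $n_j\to\infty$ and $\hbar_j^2\lambda'_{n_j}\to\tau$.

\emph{Step 2: matching the signs.} Let $n=n_j$. On $U$, both $\phi_n$ and $\phi_n'$ solve elliptic equations with smooth coefficients. By the strong maximum principle, near any of its zeros such a solution either takes both signs or vanishes identically. Its zero set therefore has positive capacity in every neighborhood of each of its points. Thus the zero sets of $\phi_n$ and $\phi_n'$ agree exactly in $U$. Since $u_j\ne0$, neither function vanishes identically on $U$.

The set where a non-zero solution vanishes together with its gradient is closed and has Hausdorff dimension at most $d-2$ \cite{HaS89}. For $d=1$ it is empty. Removing these two sets from $U$ leaves a connected set, on which $\phi_n'/\phi_n$ extends to a continuous function without zeros. After changing the sign of $\phi_n'$ if necessary, we have $\phi_n\phi_n'\ge0$ on $U$.

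\emph{Step 3: conclusion.} Apply Lemma~\ref{lem:compact} to suitable multiples of $\phi'_{n_j}(x_j+\hbar_js)$. We obtain a non-zero solution of $G'_{x_*}(D)u'=\tau u'$ on $\R^d$ with $uu'\ge0$. Theorem~\ref{thm:rigidity}, for the forms $G_{x_*}/\tau$ and $G'_{x_*}/\tau$, gives
\[
G'_{x_*}(\xi)\ge\tau=G_{x_*}(\xi).
\]
This contradicts \eqref{eq:cone} and proves the claim.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We have shown that the ordered nodal sets of a Schr\"odinger operator with smooth coefficients determine it up to the choice of unit and origin of the energy scale. For a known metric, the potential is characterized by a variational principle of Hohenberg--Kohn type. Several questions are not answered here.
\begin{enumerate}[label=(\roman*)]
\item We use almost all nodal sets. Remark~\ref{rem:sharp} shows that a number of order $N^{1-1/d}$ among the first $N$ can be too few, while Remark~\ref{rem:thin} shows that a single equidistributed subsequence suffices. We do not know whether a set of positive density is always enough.
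\item The potential is obtained by a constructive procedure, but the proof for the metric uses compactness and gives neither an algorithm nor a stability estimate. It also requires smooth coefficients on a dense open set.
\item Flat tori and Riemannian products show that the unordered nodal sets need not determine the metric. It would be interesting to know whether every such example comes from a quadratic first integral of the geodesic flow.
\item We have treated closed manifolds and Dirichlet conditions. Unknown Robin coefficients, or distributional potentials as in \cite{Cor25}, would require a replacement for Lemma~\ref{lem:Weyl}(iii) and for the use of $\arctan W$.
\end{enumerate}

\end{document}
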